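\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Cotype and the approximation property]{Cotype and embeddings into spaces with the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lifting theorem for bounded functions of independent random variables and use it to glue finite dimensional $\ell_1$ spaces together without losing cotype. The result is a separable, reflexive Banach space $X$ such that $X$ and $X^*$ have cotype $2$ and Szlenk index $\omega$, while every Banach space with the approximation property which contains $X$ contains the spaces $\ell_\infty^n$ uniformly.

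In particular, a separable space of finite cotype need not embed into a space of finite cotype with a basis, and Zippin's embedding theorem cannot be made to preserve cotype. The same example shows that a reflexive space of cotype $2$ whose dual has cotype $2$ need not be isomorphic to a Hilbert space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the Banach--Mazur theorem, every separable Banach space sits inside a space with a basis, namely $C[0,1]$. It is much harder to find a containing space with a basis which keeps the geometry of the original one. Zippin \cite{Z} showed that one can keep reflexivity or separability of the dual, and Schlumprecht \cite{S} showed that one can also keep the Szlenk index. Embeddings of this kind are the usual route to universal spaces for classes with bounded index, and they underlie Causey's computation \cite{Ca} of the Szlenk index of an injective tensor product. The construction of Bourgain and Pisier \cite{BP} keeps the property of not containing $c_0$, and Dodos \cite{D} used it to obtain universal spaces in that setting.

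Here we consider the corresponding question for cotype: does every separable space of finite cotype embed into a space of finite cotype with a basis, or at least with the approximation property? By the Maurey--Pisier theorem \cite{MP}, a space has finite cotype exactly when it does not contain the spaces $\ell_\infty^n$ uniformly, that is, when the $c_0$ version of Bourgain's ordinal index does not exceed $\omega$. So this is the first case of an analogue of Schlumprecht's theorem for that index.

The closest earlier work is Pisier's. He proved in \cite{P80} that if $X^*$ and $Z$ have cotype $2$, every approximable operator from $X$ to $Z$ factors through a Hilbert space. In \cite{P83} he constructed non-Hilbertian spaces $X$ such that $X$ and $X^*$ have cotype $2$. These spaces therefore do not embed into any space of cotype $2$ with the approximation property. However, the factorization theorem does not apply when the containing space is allowed to have cotype $q>2$, and the examples are not reflexive. To our knowledge, it has remained open whether finite cotype can always be kept, and also whether a reflexive space must be Hilbertian when it and its dual have cotype $2$.

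One example answers both questions in the negative. We construct a quotient $X$ of an $\ell_2$ sum of finite dimensional spaces such that $X$ and $X^*$ have cotype $2$, and such that no space of finite cotype with the approximation property contains an isomorphic copy of $X$ (Theorem \ref{main}). Thus $X$ is reflexive, and $X$ and $X^*$ have the least Szlenk index possible in infinite dimensions. Nothing is assumed about the dual of the containing space. This separates the result from Pisier's question of whether a space with the approximation property is $K$-convex when it and its dual have finite cotype.

Several ideas in the proof come from elsewhere. Gluing $L_1$ spaces along subspaces goes back to Kisliakov \cite{K} and Pisier \cite{P83}. From \cite{P80} we take the approximation of the Rademacher projection by noise operators, and the use of finite rank to start a self-improving inequality. Our sparse random variables replace the stable variables in Maurey's theory of summing operators \cite{M}. Lemma \ref{independent} belongs with the results giving cotype $2$ for quotients of $L_1$ by reflexive subspaces \cite{P78}, by $H^1$ \cite{B}, and by spaces of sums of independent variables \cite{RW}. The main new step is a lifting theorem for a map from $L_\infty$ onto $L_r$ with a constant independent of $r$, which lets one space defeat every finite cotype. Reflexivity is possible because our gluing relations join only consecutive levels.

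Section 2 contains definitions and two lemmas on the discrete cube. Section 3 proves the lifting theorem. In Section 4 we define a sequence of spaces $X_r$ and establish their properties. Section 5 assembles them into the example and gives its consequences.

\section{Cotype and functions on the cube}

All Banach spaces are real. Every finite set carries its uniform probability, and for a scalar or vector valued function $f$ on such a set, $\|f\|_p$ is its $L_p$ norm. A linear map between spaces of real functions on finite sets acts on vector valued functions by the same matrix. This action commutes with linear maps applied to the values.

We let $\Gamma=\{-1,1\}^n$, where $n$ is arbitrary, and write $\gamma=(\gamma_j)$ for its points. For $2\leqslant q<\infty$, a space $Z$ has \emph{cotype $q$ with constant $K$} if
$$\Bigl(\sum_{j=1}^n\|z_j\|^q\Bigr)^{1/q}\leqslant K\Bigl(\ee_\gamma\Bigl\|\sum_{j=1}^n\gamma_jz_j\Bigr\|^q\Bigr)^{1/q}$$
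for all $n$ and all $z_1,\ldots,z_n\in Z$. It has \emph{finite cotype} if this holds for some $q$ and $K$. An $\ell_2$ sum of spaces of cotype $2$ with constant $K$ has cotype $2$ with constant $K$.

An operator is \emph{approximable} if it can be approximated by finite rank operators uniformly on each compact set. A space has the \emph{approximation property} if its identity is approximable, and then every operator into it is approximable. It has the \emph{bounded approximation property} if the approximating operators can be taken uniformly bounded.

We need little about the Szlenk index $Sz$, for which we refer to \cite{Ca}. It does not increase on passing to subspaces or quotients, it is at least $\omega$ for infinite dimensional spaces, and it is at most $\omega$ for $\ell_2$ sums of finite dimensional spaces.

If $\Phi$ is a function from $\Gamma$ into a vector space, we let $\widehat\Phi(j)=\ee_\gamma\gamma_j\Phi(\gamma)$ for $1\leqslant j\leqslant n$. We say that $\Phi$ has \emph{no linear part} if all of these vanish. When the values of $\Phi$ are real functions on a finite set $S$, we also regard $\Phi$ as a function on $\Gamma\times S$, and $\|\Phi\|_\infty$ is its maximum modulus there. Bessel's inequality gives
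\begin{equation}\label{bessel}
\sum_j\widehat\Phi(j)(s)^2\leqslant \ee_\gamma\Phi(\gamma,s)^2\qquad (s\in S).
\end{equation}
The classical Riesz product provides a converse.

\begin{lemma}\label{riesz}
Let $\varphi_1,\ldots,\varphi_n$ be real functions on $S$ and let $\sigma=(\sum_j\varphi_j^2)^{1/2}$. There is $\Phi:\Gamma\to\rr^S$ such that $\widehat\Phi(j)=\varphi_j$ for all $j$, $\ee_\gamma\Phi=0$, and $|\Phi(\gamma,s)|\leqslant 2\sigma(s)$. If $\varphi_j=0$, then $\Phi$ does not depend on $\gamma_j$.
\end{lemma}

\begin{proof}
Let $\Phi=\sigma\operatorname{Im}\prod_j(1+\sqrt{-1}\,\gamma_j\varphi_j/\sigma)$ where $\sigma\neq0$, and $\Phi=0$ elsewhere. The product has modulus at most $e^{1/2}<2$. The other assertions follow on expanding it.
\end{proof}

By a \emph{split set} we mean a finite set with a given decomposition $\Omega=\{-1,1\}^I\times U$. A function on $\Omega$ has a Walsh expansion
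$$f(\varepsilon,u)=\sum_{\alpha\subset I}f_\alpha(u)\prod_{i\in\alpha}\varepsilon_i.$$
The \emph{Rademacher projection} $P$ keeps the terms with $|\alpha|=1$. For $|t|\leqslant1$, the \emph{noise operator} $W_t$ multiplies the term indexed by $\alpha$ by $t^{|\alpha|}$. Each value of $W_tf$ is a convex combination of values of $f$. Bonami's inequality \cite{Bon} states that on a cube, $\|W_t\varphi\|_r\leqslant\|\varphi\|_2$ for real $\varphi$, $r\geqslant2$, and $0\leqslant t\leqslant (r-1)^{-1/2}$.

For $r\geqslant 4$, let
$$A_r=\frac r2\,(W_{1/r}-W_{-1/r}),\qquad B_r=A_r-P.$$

\begin{lemma}\label{noise}
On any split set, $\|A_rf\|_\infty\leqslant r\|f\|_\infty$ for every vector valued $f$, and $\|B_r\varphi\|_r\leqslant r^{-1/2}\|\varphi\|_\infty$ for every real valued $\varphi$.
\end{lemma}

\begin{proof}
The first assertion is clear. The operator $B_r$ multiplies terms of odd degree $d\geqslant3$ by $r^{1-d}$ and annihilates the others. Hence $B_r\varphi=W_{1/\sqrt r}\,\psi$, where $\psi$ is obtained by multiplying the former terms by $r^{1-d/2}\leqslant r^{-1/2}$ and deleting the rest. For each $u$,
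$$\|B_r\varphi(\cdot,u)\|_r\leqslant\|\psi(\cdot,u)\|_2\leqslant r^{-1/2}\|\varphi\|_\infty.\qedhere$$
\end{proof}

\section{Lifting theorems for bounded functions}

The problem in this section is the following. We are given a linear surjection defined on $\ell_\infty(\Omega')$, a bounded function from $\Gamma$ into its range, and a lifting of the linear part of that function. We want a bounded lifting of the whole function which has the given linear part. The bound must be absolute.

\subsection{Independent variables}\label{sub:independent}

Let $(\xi_i)_{i\in I}$ be finitely many independent, symmetric, $\{-1,0,1\}$ valued random variables on a finite set $\Omega'$, with $\pi_i=\pp(\xi_i\neq0)>0$. Define $R:\ell_\infty(\Omega')\to\rr^I$ and a norm on $\rr^I$ by
$$(R\varphi)_i=\pi_i^{-1}\,\ee(\varphi\xi_i),\qquad \tn{a}=\max\Bigl\{\max_i|a_i|,\Bigl(\sum_i\pi_ia_i^2\Bigr)^{1/2}\Bigr\}.$$
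Let $\mathcal P$ consist of $\pp$ and the conditional probabilities $\pp(\,\cdot\mid\xi_i\neq0)$, $i\in I$. The functions $\pi_i^{-1/2}\xi_i$ are orthonormal, and $|(R\varphi)_i|\leqslant\ee(|\varphi|\mid\xi_i\neq0)$. Therefore
\begin{equation}\label{Rbound}
\tn{R\varphi}\leqslant\max_{\nu\in\mathcal P}\|\varphi\|_{L_2(\nu)}\leqslant\|\varphi\|_\infty.
\end{equation}

\begin{lemma}\label{independent}
If $a:\Gamma\to\rr^I$ has no linear part, there is $\Psi:\Gamma\to\ell_\infty(\Omega')$ with no linear part such that $R\Psi(\gamma)=a(\gamma)$ for all $\gamma$ and
$$\|\Psi\|_\infty\leqslant 10^5\max_\gamma\tn{a(\gamma)}.$$
\end{lemma}

\begin{proof}
Assume $\max_\gamma\tn{a(\gamma)}\leqslant1$. Let $Y(\gamma)=\sum_ia_i(\gamma)\xi_i$. Then $RY(\gamma)=a(\gamma)$ and $Y$ has no linear part. We will truncate $Y$ and correct the errors.

For each $\gamma$,
$$\ee Y(\gamma)^4\leqslant\sum_i\pi_ia_i(\gamma)^4+3\Bigl(\sum_i\pi_ia_i(\gamma)^2\Bigr)^2\leqslant4.$$
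The same estimate holds with any one summand omitted. Conditioning on $\xi_i\neq0$ does not change the joint law of the other variables, and $|a_i\xi_i|\leqslant1$. Hence $\|Y(\gamma)\|_{L_4(\nu)}\leqslant1+\sqrt2\leqslant3$ for all $\nu\in\mathcal P$.

Let $M=30$ and put
$$D=\{\omega\in\Omega':\ee_\gamma Y(\gamma,\omega)^4\leqslant M^4\},\qquad \Theta=Y\,1_D\,1_{\{|Y|\leqslant M^3\}}.$$
Fix $\gamma$ and $\nu\in\mathcal P$. By Markov's inequality, the set where $\Theta(\gamma)\neq Y(\gamma)$ has $\nu$ measure at most $81M^{-4}+81M^{-12}\leqslant162M^{-4}$. H\"older's inequality gives
$$\|Y(\gamma)-\Theta(\gamma)\|_{L_2(\nu)}\leqslant 3\cdot162^{1/4}/M\leqslant 11/M.$$
By \eqref{Rbound}, $\tn{a(\gamma)-R\Theta(\gamma)}\leqslant11/M$.

If $\omega\notin D$, then $\Theta(\cdot,\omega)=0$. If $\omega\in D$, we apply \eqref{bessel} to $\Theta-Y$, which has the same linear part as $\Theta$, and obtain
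$$\sum_j\widehat\Theta(j)(\omega)^2\leqslant\ee_\gamma\bigl(Y^21_{\{|Y|>M^3\}}\bigr)(\gamma,\omega)\leqslant M^{4}/M^{6}=M^{-2}.$$
By Lemma \ref{riesz} there is $\Theta'$ with the same linear part as $\Theta$ and with $\|\Theta'\|_\infty\leqslant2/M$. Then $\Psi_1=\Theta-\Theta'$ has no linear part, $\|\Psi_1\|_\infty\leqslant M^3+1$, and
$$\max_\gamma\tn{a(\gamma)-R\Psi_1(\gamma)}\leqslant13/M<1/2.$$
The function $a-R\Psi_1$ again has no linear part, so we may repeat the argument on it. Summing the resulting geometric series gives $\Psi$ with $\|\Psi\|_\infty\leqslant2(M^3+1)<10^5$.
\end{proof}

\subsection{A map onto $L_r$}\label{sub:Q}

Fix an integer $r\geqslant4$ and a set $\Omega$ with $N$ points. Let $L\geqslant0$ be the largest integer with $2^{rL}\leqslant N$. Let $I=\Omega\times\{0,\ldots,L\}$ and define the split set
$$\Omega'=\{-1,1\}^I\times\{1,\ldots,N\}^I.$$
For $i=(\omega,l)\in I$, let $\xi_i(\varepsilon,u)=\varepsilon_i1_{\{u_i\leqslant2^{rl}\}}$. These variables are as in Section \ref{sub:independent}, with $\pi_i=2^{rl}/N$. Writing $a\in\rr^I$ as a list $(a_0,\ldots,a_L)$ of functions on $\Omega$, we have
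$$\tn a=\max\Bigl\{\max_l\|a_l\|_\infty,\Bigl(\sum_l2^{rl}\|a_l\|_2^2\Bigr)^{1/2}\Bigr\}.$$
Define $\Lambda:\rr^I\to L_r(\Omega)$ and $Q:\ell_\infty(\Omega')\to L_r(\Omega)$ by
$$\Lambda a=\sum_{l=0}^L2^la_l,\qquad Q=\Lambda R.$$

\begin{lemma}\label{scales}
\begin{enumerate}[(i)]
\item Each $g\in L_r(\Omega)$ equals $\Lambda b$ for some $b$ with $\tn b\leqslant4\|g\|_r$.
\item Suppose $e:\Gamma\to\rr^I$ satisfies $\Lambda\widehat e(j)=0$ for all $j$. Then there is $v:\Gamma\to\ker\Lambda$ with the same linear part as $e$ and with $\max_\gamma\tn{v(\gamma)}\leqslant8\max_\gamma\tn{e(\gamma)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Assume $\|g\|_r=1/4$, so that $\|g\|_\infty\leqslant N^{1/r}/4<2^L$. Let $b_0=g1_{\{|g|\leqslant1\}}$, and for $1\leqslant l\leqslant L$ let $b_l=2^{-l}g1_{\{2^{l-1}<|g|\leqslant2^l\}}$. Then $\Lambda b=g$ and $|b_l|\leqslant1$. Also $\sum_l2^{rl}b_l^2\leqslant g^2+(2|g|)^r$ pointwise, and the right side has mean at most $1/16+2^{-r}<1$.

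(ii) Assume $\max_\gamma\tn{e(\gamma)}\leqslant1$. Let $\sigma_l=(\sum_j\widehat e_l(j)^2)^{1/2}$, a function on $\Omega$, and let $\beta_l=2^{rl/2}\|\sigma_l\|_2$. By \eqref{bessel}, $\sigma_l\leqslant1$ and $\sum_l\beta_l^2\leqslant1$. For $-1\leqslant k\leqslant L$, put
$$h_{k,j}=\sum_{l\leqslant k}2^l\,\widehat e_l(j)=-\sum_{l>k}2^l\,\widehat e_l(j).$$
Apply Lemma \ref{riesz} to $(h_{k,j})_j$ to obtain $H_k:\Gamma\to\rr^\Omega$. Then $H_{-1}=H_L=0$, and the two expressions for $h_{k,j}$ give
$$|H_k(\gamma)|\leqslant2^{k+2},\qquad |H_k(\gamma)|\leqslant2\sum_{l>k}2^l\sigma_l.$$
Let $v_l=2^{-l}(H_l-H_{l-1})$ for $0\leqslant l\leqslant L$. Then $\Lambda v(\gamma)=0$ and $\widehat v_l(j)=\widehat e_l(j)$. The first bound gives $|v_l|\leqslant6$. Since $r/2-1\geqslant1$, the second gives
$$2^{rl/2}\|v_l(\gamma)\|_2\leqslant4\sum_{p\geqslant l}2^{-(r/2-1)(p-l)}\beta_p\leqslant4\sum_{p\geqslant l}2^{-(p-l)}\beta_p.$$
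As a sequence in $l$, the right side has $\ell_2$ norm at most $8$.
\end{proof}

\begin{theorem}[Lifting theorem]\label{lifting}
There is an absolute constant $C\geqslant2$ with the following property. Let $T:\ell_\infty(\Omega')\to W$ be either
\begin{enumerate}[(a)]
\item a map $R$ as in Section \ref{sub:independent}, with $W=(\rr^I,\tn{\cdot})$, or
\item a map $Q$ as in Section \ref{sub:Q}, with $W=L_r(\Omega)$.
\end{enumerate}
Suppose $G:\Gamma\to W$ and $\varphi_1,\ldots,\varphi_n\in\ell_\infty(\Omega')$ satisfy $T\varphi_j=\widehat G(j)$ for all $j$. Then there is $\Phi:\Gamma\to\ell_\infty(\Omega')$ such that $T\Phi(\gamma)=G(\gamma)$ for all $\gamma$, $\widehat\Phi(j)=\varphi_j$ for all $j$, and
$$\|\Phi\|_\infty\leqslant C\Bigl(\Bigl\|\Bigl(\sum_j\varphi_j^2\Bigr)^{1/2}\Bigr\|_\infty+\max_\gamma\|G(\gamma)\|_W\Bigr).$$
\end{theorem}

\begin{proof}
Call the two terms in the last parentheses $\sigma$ and $g$. By Lemma \ref{riesz}, choose $\Phi_0$ with $\widehat\Phi_0(j)=\varphi_j$ and $\|\Phi_0\|_\infty\leqslant2\sigma$.

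In case (a), let $a=G-R\Phi_0$. It has no linear part, and $\tn{a(\gamma)}\leqslant g+2\sigma$.

In case (b), use Lemma \ref{scales}(i) to choose $b(\gamma)$ with $\Lambda b(\gamma)=G(\gamma)$ and $\tn{b(\gamma)}\leqslant4g$. Let $e=b-R\Phi_0$. Then $\tn{e(\gamma)}\leqslant4g+2\sigma$ and $\Lambda\widehat e(j)=\widehat G(j)-Q\varphi_j=0$. Take $v$ from Lemma \ref{scales}(ii) and let $a=e-v$. It has no linear part, and $\tn{a(\gamma)}\leqslant9(4g+2\sigma)$.

In either case, let $\Psi$ be given by Lemma \ref{independent} and put $\Phi=\Phi_0+\Psi$. Then $\widehat\Phi(j)=\varphi_j$ and the norm estimate holds. In case (a), $R\Phi=G$. In case (b), $R\Phi=b-v$, so $Q\Phi=G$.
\end{proof}

The choice of $Q$ is explained by the next lemma, which is the only place where the cotype of the containing space enters.

\begin{lemma}\label{cotypeQ}
Suppose $Z$ has cotype $q$ with constant $K$, and $r\geqslant2q$. Then $\|Qf\|_q\leqslant2K\|Pf\|_q$ for every $f:\Omega'\to Z$.
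\end{lemma}

\begin{proof}
Write $Pf(\varepsilon,u)=\sum_{i\in I}\varepsilon_if_i(u)$. For $i=(\omega,l)$, the vector $(Rf)_i$ is the average of $f_i(u)$ over the event $\{u_i\leqslant2^{rl}\}$, which has probability $\pi_i$. By Jensen's inequality and cotype,
$$\sum_l2^{rl}\|(Rf)_l\|_q^q=\sum_i\pi_i\|(Rf)_i\|^q\leqslant\ee_u\sum_i\|f_i(u)\|^q\leqslant K^q\|Pf\|_q^q.$$
Hence $\|(Rf)_l\|_q\leqslant4^{-l}K\|Pf\|_q$. Multiply by $2^l$ and sum over $l$.
\end{proof}

\section{The spaces $X_r$}

\subsection{Definition and remarks}

We define the dual space first. Its members are sequences of bounded functions in which each function prescribes certain first order coefficients of the next. There are two kinds of relations. The first obstructs approximation by finite rank operators, and the second gives the dual space cotype $2$.

Fix an integer $r\geqslant4$, and let $C$ be the constant of Theorem \ref{lifting}. We define finite sets $\Omega_m\subset S_m$, with each $\Omega_m$ split. Let $\Omega_1=S_1=\{-1,1\}^{r^4}$, whose second factor is a point. Given $\Omega_m$ and $S_m$, let $\Omega_{m+1}=\Omega_m'$ as in Section \ref{sub:Q}. Let $\mathcal M_m$ be the finite set of functions $\mu:S_m\to[0,\infty)$ whose values are integer multiples of $1/|S_m|$ and have sum at most $2$. Let $S_{m+1}$ be the disjoint union
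$$S_{m+1}=\Omega_{m+1}\sqcup\bigl(\mathcal M_m\times\{-1,1\}^{S_m}\bigr).$$

We say that $\varphi\in\ell_\infty(S_m)$ is \emph{linked} to $\psi\in\ell_\infty(S_{m+1})$ if
\begin{equation}\label{link1}
Q(\psi|_{\Omega_{m+1}})=\frac{\sqrt r}{2C}\,B_r(\varphi|_{\Omega_m})
\end{equation}
and, with $\delta$ ranging over $\{-1,1\}^{S_m}$,
\begin{equation}\label{link2}
\ee_\delta\,\delta_s\psi(\mu,\delta)=\frac{\sqrt{\mu(s)}}{4C}\,\varphi(s)\qquad(\mu\in\mathcal M_m,\ s\in S_m).
\end{equation}
By Lemma \ref{noise}, the right side of \eqref{link1} has $L_r$ norm at most $\|\varphi\|_\infty/(2C)$. For fixed $\mu$, the right side of \eqref{link2} has Euclidean norm at most $\|\varphi\|_\infty/(2C)$ as a vector indexed by $s$.

Define
$$V_r=\Bigl\{(\varphi_m)\in\Bigl(\bigoplus_m\ell_\infty(S_m)\Bigr)_{\ell_2}:\varphi_m\text{ is linked to }\varphi_{m+1}\text{ for all }m\Bigr\}$$
and $X_r=V_r^*$. The space $V_r$ is a closed subspace of a separable, reflexive space. Hence $X_r^*=V_r$, and $X_r$ is a quotient of an $\ell_2$ sum of finite dimensional $\ell_1$ spaces.

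\begin{lemma}\label{tower}
Let $\varphi^1,\ldots,\varphi^n\in V_r$ and $\sigma_m=\|(\sum_j(\varphi^j_m)^2)^{1/2}\|_\infty$. Suppose $\Phi_1:\Gamma\to\ell_\infty(S_1)$ satisfies $\widehat\Phi_1(j)=\varphi_1^j$ for all $j$. Then there are $\Phi_m:\Gamma\to\ell_\infty(S_m)$, $m\geqslant2$, such that for all $m\geqslant1$, $j$, and $\gamma$, the function $\Phi_m(\gamma)$ is linked to $\Phi_{m+1}(\gamma)$, $\widehat\Phi_m(j)=\varphi^j_m$, and
$$\|\Phi_{m+1}\|_\infty\leqslant C\sigma_{m+1}+\tfrac12\|\Phi_m\|_\infty.$$
\end{lemma}

\begin{proof}
Suppose $\Phi_m$ has been chosen. Let $G(\gamma)$ be the right side of \eqref{link1} for $\varphi=\Phi_m(\gamma)$. Since $\widehat\Phi_m(j)=\varphi^j_m$ is linked to $\varphi^j_{m+1}$, we have $\widehat G(j)=Q(\varphi^j_{m+1}|_{\Omega_{m+1}})$. Also $\|G(\gamma)\|_r\leqslant\|\Phi_m\|_\infty/(2C)$. Theorem \ref{lifting}(b) defines $\Phi_{m+1}$ on $\Omega_{m+1}$ with the required properties.

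On each cube $\{\mu\}\times\{-1,1\}^{S_m}$, argue in the same way with \eqref{link2} and Theorem \ref{lifting}(a), taking $\xi_s=\delta_s$. Here every $\pi_s$ is $1$, so $\tn\cdot$ is the Euclidean norm.
\end{proof}

\subsection{First property: Cotype of the space}

\begin{proposition}\label{cotypeX}
The space $X_r$ has cotype $2$ with constant $2C$.
\end{proposition}

\begin{proof}
Let $\varphi^1,\ldots,\varphi^n\in V_r$ satisfy $\sum_j\|\varphi^j\|^2\leqslant1$. With $\sigma_m$ as in Lemma \ref{tower},
$$\sum_m\sigma_m^2\leqslant\sum_m\sum_j\|\varphi^j_m\|_\infty^2\leqslant1.$$
Choose $\Phi_1$ by Lemma \ref{riesz}, so that $\|\Phi_1\|_\infty\leqslant C\sigma_1$, and continue by Lemma \ref{tower}. Then $\|\Phi_m\|_\infty\leqslant C\sum_{l\leqslant m}2^{l-m}\sigma_l$, whence $(\sum_m\|\Phi_m\|_\infty^2)^{1/2}\leqslant2C$. Thus $\Phi(\gamma)=(\Phi_m(\gamma))_m$ lies in $V_r$ and has norm at most $2C$, and $\widehat\Phi(j)=\varphi^j$. For $x_1,\ldots,x_n\in X_r$,
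$$\sum_jx_j(\varphi^j)=\ee_\gamma\Bigl(\sum_j\gamma_jx_j\Bigr)(\Phi(\gamma))\leqslant2C\,\ee_\gamma\Bigl\|\sum_j\gamma_jx_j\Bigr\|.$$
The supremum of the left side over all such $(\varphi^j)$ is $(\sum_j\|x_j\|^2)^{1/2}$.
\end{proof}

\subsection{Second property: Cotype of the dual}

\begin{proposition}\label{cotypeV}
The space $V_r$ has cotype $2$ with constant $8C$.
\end{proposition}

\begin{proof}
Let $\varphi^1,\ldots,\varphi^n\in V_r$. We claim that for each $m$,
\begin{equation}\label{level}
\Bigl(\sum_j\|\varphi^j_m\|_\infty^2\Bigr)^{1/2}\leqslant8C\,\ee_\gamma\Bigl\|\sum_j\gamma_j\varphi^j_{m+1}\Bigr\|_\infty.
\end{equation}
Squaring and summing over $m$ then gives the proposition.

We may assume that the left side of \eqref{level} is $1$. Choose $s_j\in S_m$ so that $c_j=\varphi^j_m(s_j)$ has modulus $\|\varphi^j_m\|_\infty$. For $s\in S_m$, let $J_s=\{j:s_j=s\}$. Let $\mu(s)$ be the least positive multiple of $1/|S_m|$ which is at least $\sum_{j\in J_s}c_j^2$. The sum of these numbers is at most $2$, so $\mu\in\mathcal M_m$.

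By Lemma \ref{riesz}, for each $s$ there is a mean zero function $p_s:\Gamma\to[-1,1]$, depending only on the coordinates in $J_s$, such that
$$\widehat p_s(j)=\frac{c_j}{2\sqrt{\mu(s)}}\qquad(j\in J_s).$$
Choose $\gamma$ uniformly, and given $\gamma$, choose independent signs $\delta_s$ with means $p_s(\gamma)$. The sets $J_s$ are disjoint and the functions $p_s$ have mean zero. Therefore, for $\alpha\subset S_m$, the expectation
$$\ee\,\gamma_j\prod_{s\in\alpha}\delta_s=\ee_\gamma\,\gamma_j\prod_{s\in\alpha}p_s(\gamma)$$
vanishes unless $\alpha=\{s_j\}$, in which case it is $\widehat p_{s_j}(j)$. Expanding $\varphi^j_{m+1}(\mu,\cdot)$ in its Walsh series and using \eqref{link2}, we obtain
$$\ee\sum_j\gamma_j\varphi^j_{m+1}(\mu,\delta)=\sum_j\frac{c_j}{2\sqrt{\mu(s_j)}}\cdot\frac{\sqrt{\mu(s_j)}}{4C}\,c_j=\frac1{8C}.$$
This proves \eqref{level}.
\end{proof}

\subsection{Third property: Operators into spaces of finite cotype}

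Define $f_m:\Omega_m\to X_r$ by $f_m(\omega)(\varphi)=\varphi_m(\omega)$ for $\varphi\in V_r$. These vectors have norm at most $1$. Relation \eqref{link1} says that $B_rf_m=2Cr^{-1/2}Qf_{m+1}$, or equivalently
\begin{equation}\label{identity}
Pf_m=A_rf_m-\frac{2C}{\sqrt r}\,Qf_{m+1}.
\end{equation}
We show that the values of $Pf_1$ are large, but that an approximable operator into a space of finite cotype must make them small on average.

\begin{lemma}\label{large}
For every $\varepsilon\in\Omega_1$, $\|Pf_1(\varepsilon)\|\geqslant r^2/4$.
\end{lemma}

\begin{proof}
Let $\psi(\varepsilon')=\operatorname{sign}\sum_i\varepsilon_i\varepsilon_i'$ on $\Omega_1$. Apply Lemma \ref{tower} with $n=1$, $\varphi^1=0$, and $\Phi_1$ constantly equal to $\psi$. Evaluating at any $\gamma$ gives $\varphi\in V_r$ with $\varphi_1=\psi$ and $\|\varphi_m\|_\infty\leqslant2^{1-m}$, so $\|\varphi\|\leqslant2$. By Khintchine's inequality,
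$$Pf_1(\varepsilon)(\varphi)=P\psi(\varepsilon)=\ee_{\varepsilon'}\Bigl|\sum_{i=1}^{r^4}\varepsilon_i\varepsilon_i'\Bigr|\geqslant r^2/2.\qedhere$$
\end{proof}

\begin{proposition}\label{small}
Suppose $Z$ has cotype $q$ with constant $K$, and
\begin{equation}\label{rlarge}
r\geqslant\max\{2q,(16CK)^2\}.
\end{equation}
Then every approximable operator $T:X_r\to Z$ satisfies
$$\ee_\varepsilon\|T(Pf_1(\varepsilon))\|\leqslant2r\|T\|.$$
\end{proposition}

\begin{proof}
For any operator $T:X_r\to Z$, let $\kappa_m(T)=\|P(Tf_m)\|_q$, the norm being that of $L_q(\Omega_m;Z)$. Apply $T$ to \eqref{identity}. By Lemmas \ref{noise} and \ref{cotypeQ},
\begin{equation}\label{recursion}
\kappa_m(T)\leqslant r\|Tf_m\|_\infty+\frac{4CK}{\sqrt r}\,\kappa_{m+1}(T)\leqslant r\|Tf_m\|_\infty+\frac14\,\kappa_{m+1}(T).
\end{equation}

Suppose first that $T$ has finite rank, say $Tx=\sum_{k=1}^dx(\varphi^k)z_k$ with $\varphi^k\in V_r$. By the inequalities of Khintchine and Bessel, $\|P\varphi\|_q\leqslant\sqrt q\,\|\varphi\|_\infty$ for a real function $\varphi$ on any split set. Hence
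$$\sup_m\kappa_m(T)\leqslant\sqrt q\sum_k\|\varphi^k\|\,\|z_k\|<\infty.$$
We may therefore iterate \eqref{recursion} and let the remainder tend to zero. The set
$$\mathcal K=\{0\}\cup\{2^{1-m}f_m(\omega):m\geqslant1,\ \omega\in\Omega_m\}$$
is a compact subset of the unit ball of $X_r$, and we obtain
\begin{equation}\label{compact}
\kappa_1(T)\leqslant r\sum_{m\geqslant1}4^{1-m}\|Tf_m\|_\infty\leqslant2r\max_{x\in\mathcal K}\|Tx\|.
\end{equation}
The two outer terms of \eqref{compact} are continuous under uniform convergence on $\mathcal K$. So the inequality between them holds for every approximable $T$. Finally, $\ee_\varepsilon\|T(Pf_1(\varepsilon))\|\leqslant\kappa_1(T)$.
\end{proof}

\section{Classes of Banach spaces with finite cotype}

\subsection{The example}

Let $X=\bigl(\bigoplus_{r\geqslant4}X_r\bigr)_{\ell_2}$.

\begin{theorem}\label{main}
The space $X$ has the following properties.
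\begin{enumerate}[(i)]
\item It is a quotient of an $\ell_2$ sum of finite dimensional spaces. In particular it is separable and reflexive, and $Sz(X)=Sz(X^*)=\omega$.
\item Both $X$ and $X^*$ have cotype $2$.
\item No isomorphic embedding of $X$ into a space of finite cotype is approximable. In particular, every Banach space with the approximation property which contains an isomorphic copy of $X$ contains the spaces $\ell_\infty^n$ uniformly.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By construction, $X^*=(\bigoplus_rV_r)_{\ell_2}$ is a subspace of an $\ell_2$ sum of finite dimensional spaces, so $X$ is a quotient of one. It is infinite dimensional because each $X_r$ is non-zero by Lemma \ref{large}. The values of the indices follow from the facts recalled in Section 2.

(ii) The constants in Propositions \ref{cotypeX} and \ref{cotypeV} do not depend on $r$.

(iii) Suppose that $Z$ has cotype $q$ with constant $K$, and that $J:X\to Z$ is approximable with $\|Jx\|\geqslant\|x\|$ for all $x$. For every $r$ satisfying \eqref{rlarge}, Lemma \ref{large} and Proposition \ref{small}, applied to $J|_{X_r}$, give $r^2/4\leqslant2r\|J\|$. This is false for $r>8\|J\|$. The last assertion follows from the Maurey--Pisier theorem.
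\end{proof}

Since Hilbert spaces have cotype $2$ and the approximation property, we obtain a reflexive counterpart of the examples in \cite{P83}.

\begin{corollary}
There is a separable, reflexive Banach space which is not isomorphic to a Hilbert space, although it and its dual have cotype $2$.
\end{corollary}

\subsection{Bases and universal spaces}

\begin{corollary}
Let $\mathcal C$ be the class of separable, reflexive spaces of cotype $2$ with Szlenk index $\omega$. Some member of $\mathcal C$ embeds into no space of finite cotype with a basis or a finite dimensional decomposition. Every space with the approximation property which is universal for $\mathcal C$ fails to have finite cotype.
\end{corollary}

\begin{proof}
We have $X\in\mathcal C$, and a space with a finite dimensional decomposition has the approximation property.
\end{proof}

\begin{remark}
By Schlumprecht's theorem \cite{S}, $X$ embeds into a reflexive space with a basis and with Szlenk index $\omega$. So in Theorem \ref{main}(iii), the spaces $\ell_\infty^n$ cannot be replaced by $c_0$. We do not know whether some separable space of finite cotype, necessarily without the approximation property, is universal for $\mathcal C$.
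\end{remark}

\subsection{Bi-Lipschitz embeddings}

Proposition \ref{small} can also be applied to derivatives, which gives a metric form of the obstruction.

\begin{theorem}
The space $X$ admits no bi-Lipschitz embedding into a Banach space which has finite cotype and the bounded approximation property.
\end{theorem}

\begin{proof}
Suppose that $Z$ has cotype $q$ with constant $K$, and that its identity is approximable by finite rank operators of norm at most $\lambda$. Suppose that $F:X\to Z$ satisfies $\|x-y\|\leqslant\|F(x)-F(y)\|\leqslant D\|x-y\|$. Fix $r$ satisfying \eqref{rlarge} and restrict $F$ to $X_r$. Let $h_\varepsilon=Pf_1(\varepsilon)$ for $\varepsilon\in\Omega_1$, and let $E$ be the span of these vectors. Choose large closed balls $B\subset B'$ in $E$ such that $B+[0,1]h_\varepsilon\subset B'$ for all $\varepsilon$ and $\operatorname{vol}B'\leqslant2\operatorname{vol}B$.

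Choose a finite rank operator $S$ on $Z$ with $\|S\|\leqslant\lambda$ and $\|SF-F\|\leqslant1/4$ on $B'$. By smoothing $SF$ along a dense sequence of directions (see \cite[Chapter 6]{BL}), we find a $\lambda D$-Lipschitz map $G:X_r\to S(Z)$ which is G\^ateaux differentiable everywhere and is uniformly within $1/4$ of $SF$. For $x\in B$, Lemma \ref{large} gives
$$\frac{r^2}4-1\leqslant\|G(x+h_\varepsilon)-G(x)\|\leqslant\int_0^1\|G'(x+th_\varepsilon)h_\varepsilon\|\,dt.$$
Average over $x\in B$ and over $\varepsilon$. Each $G'(x)$ has finite rank and norm at most $\lambda D$, so Proposition \ref{small} yields
$$\frac{r^2}4-1\leqslant2\sup_{x\in B'}\ee_\varepsilon\|G'(x)h_\varepsilon\|\leqslant4r\lambda D.$$
This is false for large $r$.
\end{proof}

\end{document}
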